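\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\GL{\operatorname{GL}}
\def\Sym{\operatorname{Sym}}
\def\Aut{\operatorname{Aut}}
\def\As{\operatorname{As}}
\def\Ind{\operatorname{Ind}}
\def\Nm{{\rm N}}
\def\p{\mathfrak{p}}
\def\W{\mathcal{W}}
\def\sg{{}^\sigma\!}
\def\tpi{(2\pi\sqrt{-1})}
\def\ab{|\cdot|}

\title[Even symmetric power $L$-functions]{On Deligne's conjecture for even symmetric power $L$-functions of Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

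\begin{document}
\begin{abstract}
We establish the automorphic form of Deligne's conjecture for every even symmetric power of every Hilbert modular newform of cohomological weight, twisted by any finite order character. Weight two is allowed, the level and the totally real field are arbitrary, and the formula is equivariant under all of $\Aut(\C)$. The main step is a cross-ratio formula for central Rankin--Selberg values over CM-fields which needs no gaps in the weights.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a totally real field $F$ of degree $d$ and discriminant $D_F$, and a cohomological cuspidal automorphic representation $\Pi$ of $\GL_2(\A_F)$. We write $\omega$ for its central character, $|\omega|=\ab^{\sf w}$, and $\kappa_v\geq2$ for its weight at a real place $v$. Let $\Vert f_\Pi\Vert$ be the Petersson norm of its normalized newform, with the conventions of \cite[\S\,1]{Che23}, and set
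\[
\Omega(\Pi)=\tpi^{\sum_v\kappa_v}\cdot(\sqrt{-1})^{d{\sf w}}\cdot\Vert f_\Pi\Vert .
\]
For $n\geq1$, $m\in\Z$, and a finite order Hecke character $\chi$ of $F$ with Gauss sum $G(\chi)$ (see \cite[\S\,2.4]{Che23}), set
\[
L_n(s,\Pi,\chi)=L(s,\Pi,\Sym^{2n}\otimes\,\omega^{-n}\chi),\qquad
\Lambda_F(m,\chi)=|D_F|^{1/2}\cdot\tpi^{dm}\cdot G(\chi).
\]
All $L$-functions in this paper omit the archimedean factors. Critical points for $L_n(s,\Pi,\chi)$ exist only if $\chi$ has the same sign ${\rm sgn}(\chi)$ at all real places. They then form the two sets
\[
{\rm Crit}^+=\{1\leq m\leq\min_v\kappa_v-1 \mid (-1)^{m+n}={\rm sgn}(\chi)\},\qquad {\rm Crit}^-=\{1-m\mid m\in{\rm Crit}^+\}.
\]
In terms of Petersson norms, the conjecture of Deligne \cite{Del79} reads as follows.

\begin{conj}\label{C:main}
Let $m\in{\rm Crit}^+$ and $e=n+1$, or let $m\in{\rm Crit}^-$ and $e=n$. For every $\sigma\in\Aut(\C)$,
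\[
\sigma\left(\frac{L_n(m,\Pi,\chi)}{\Lambda_F(m,\chi)^{e}\cdot\Omega(\Pi)^{n(n+1)/2}}\right)
=\frac{L_n(m,\sg\Pi,\sg\chi)}{\Lambda_F(m,\sg\chi)^{e}\cdot\Omega(\sg\Pi)^{n(n+1)/2}}.
\]
\end{conj}

For $n=2$ this is \cite[Conjecture 1.1]{Che23}, with $\chi$ there replaced by $\chi\cdot(\omega\ab^{-\sf w})^{-2}$. Our first main result has no hypothesis on $F$, $\Pi$, $\chi$, or $n$.

\begin{thm}\label{T:main}
Conjecture \ref{C:main} holds.
\end{thm}

The case $n=1$ goes back to Sturm \cite{Stu89} and Im \cite{Im91}. Building on Grobner--Lin \cite{GL21} and Morimoto \cite{Mor21}, Chen \cite[Theorem 1.4]{Che23} proved the case $n=2$ when all $\kappa_v\geq3$. The case $n=3$ is treated in \cite{Mor21} and \cite{Che21} for weights at least $6$. For $F=\Q$ and weight at least $5$, Chen \cite{Che26} proved Deligne's conjecture for all symmetric powers. For non-CM forms and $n\geq2$, these results leave out every $\Pi$ with some $\kappa_v=2$, and in particular all elliptic curves. The reason is that the auxiliary Rankin--Selberg $L$-functions then have only a central critical point, where they may vanish.

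Our second main result concerns these central values. It is the analogue over CM-fields, at the center, of the cross-ratio formula conjectured by Chen and proved by him over $\Q$ for $6$-regular weights \cite[\S\,1.1]{Che26}. A \emph{pure sum of weight $w$} is an isobaric sum of essentially conjugate self-dual $L$-algebraic cuspidal representations of weight $w$, with regular infinity type (see \S\,\ref{SS:blocks}).

\begin{thm}\label{T:cross}
Over a CM-field, let $\Sigma_1,\Sigma_2$ be pure sums of weight $w$ with $\Sigma_{1,\infty}=\Sigma_{2,\infty}$, and let $X_1,X_2$ be pure sums of weight $w-1$ with $X_{1,\infty}=X_{2,\infty}$. Consider the central values $L_{ij}=L(0,\Sigma_i\times X_j^\vee)$ and $L_{ij}^\sigma=L(0,\sg\Sigma_i\times\sg X_j^\vee)$ for $\sigma\in\Aut(\C)$. Then $L_{ij}=0$ if and only if $L_{ij}^\sigma=0$. If $L_{12}L_{21}\neq0$, then
\[
\sigma\left(\frac{L_{11}L_{22}}{L_{12}L_{21}}\right)=\frac{L^\sigma_{11}L^\sigma_{22}}{L^\sigma_{12}L^\sigma_{21}}.
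\]
\end{thm}

As in \cite{Che26}, we deduce Theorem \ref{T:main} by comparing $\Pi$ with a CM form through cross ratios and the decomposition $\Sym^{j-1}\otimes\Sym^1=\Sym^j\oplus\,(\Sym^{j-2}\otimes\det)$. As in \cite{Mor21} and \cite{Che23}, the even symmetric powers enter through Asai $L$-values. Three further ingredients let us work at the center. First, we twist the decomposition by a cuspidal representation $X$ of large rank, chosen so that all the central values that occur are non-zero at once. The twisted $L$-functions are not self-dual, so root numbers cause no obstruction. Second, we make $\Pi\otimes X$ automorphic by passing to a field that is chosen before $X$. Third, we prove the rationality theorem for $\GL_N\times\GL_{N-1}$ when neither representation is cuspidal.

\begin{rmk}
We use the endoscopic classifications \cite{Art13} and \cite{Mok15} as published. Odd symmetric powers are not treated here. Our return from the auxiliary field to $F$ uses Brauer's theorem, which requires non-zero $L$-values, and for odd powers in weight two the only critical value is central.
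\end{rmk}

In \S\,\ref{S:proof} we derive Theorem \ref{T:main} from Theorem \ref{T:cross} and some auxiliary statements, which the later sections prove. Whittaker periods of isobaric sums are defined in \S\,\ref{S:periods} and related to Rankin--Selberg values in \S\,\ref{S:RS}. The non-vanishing theorem is proved in \S\,\ref{S:NV}, and Theorem \ref{T:cross} in \S\,\ref{S:cross}. In \S\,\ref{S:Asai} we treat CM forms and Asai $L$-values. The appendix deals with the automorphy of $\Pi\otimes X$.

\section{Notation and convention}

\subsection{Galois equivariance}
Let $x$ be a number attached to some automorphic data, and $x^\sigma$ the number attached to the $\sigma$-conjugate data. If all $x^\sigma$ are non-zero, we define
\[
[x]:\Aut(\C)\longrightarrow\C^\times,\qquad [x](\sigma)=\sigma(x)/x^\sigma,
\]
and write $x\sim y$ for $[x]=[y]$. The Euler factors of our $L$-functions at integers are Galois equivariant. So the class of an $L$-value does not change if we drop finitely many Euler factors without poles.

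We have $L(m,\chi)\sim\Lambda_F(m,\chi)$ when $m\geq1$ and ${\rm sgn}(\chi)=(-1)^m$ \cite[Theorem 3.3-(4)]{Che23}. Suppose that $\chi=\sum_jn_j\Ind_{F_j}^F\chi_j$ as virtual Artin representations, with $F_j$ totally real and ${\rm sgn}(\chi_j)={\rm sgn}(\chi)$. Since $\sum_jn_j[F_j:F]=1$, it follows that
\begin{equation}\label{E:inductive}
\Lambda_F(m,\chi)\sim\prod_j\Lambda_{F_j}(m,\chi_j)^{n_j}\qquad(m\in\Z).
\end{equation}

\subsection{CM-fields and blocks}\label{SS:blocks}
Let $E$ be a totally imaginary quadratic extension of $F$, with conjugation $c$, norm $\Nm$, and quadratic character $\eta$. Fix a CM-type $\{\iota_v\}$.

A \emph{block} of rank $n$ and weight $w\in\Z$ is a cuspidal automorphic representation $\Sigma$ of $\GL_n(\A_E)$ with two properties. First, $\Sigma^\vee=\Sigma^c\otimes\chi\circ\Nm$ for an algebraic Hecke character $\chi$ of $F$ of parallel signature. Second, the parameter of $\Sigma_v$ for $v\mid\infty$ is $\bigoplus_az^a\bar z^{w-a}$, where $a$ runs over $n$ distinct integers. We call the numbers $a$ the \emph{exponents} at $\iota_v$, and the numbers $w-a$ the exponents at $\bar\iota_v$. Algebraic Hecke characters of $E$ are blocks, and they exist with any weight and any exponents at the $\iota_v$. For a block $\Sigma$, the twist $\Sigma\ab^{-w/2}$ is tempered everywhere \cite{Car12}. The twist $\widetilde\Sigma=\Sigma\ab^{(1-n)/2}$ is cohomological, and we define the block $\sg\Sigma$ by conjugating $\widetilde\Sigma$ \cite{Clo90}.

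An isobaric sum of blocks of total rank $N$ is \emph{admissible} if:
\begin{itemize}
\item[(A1)] its exponents at each embedding are distinct, and their order is reversed on passing from $\iota_v$ to $\bar\iota_v$;
\item[(A2)] the weights of any two blocks are equal or differ by more than $2N$.
\end{itemize}
It is \emph{pure} if it is admissible and all blocks have the same weight.

To study $L(0,\Psi\times X^\vee)$ we mark points on the real line, separately for each embedding. An exponent $a$ of $\Psi$ gives the \emph{red point} $a$, and an exponent $b$ of $X$ gives the \emph{blue point} $b+\frac12$. The point $s=0$ is critical exactly when each red point and each blue point exchange their order on passing from $\iota_v$ to $\bar\iota_v$. Admissible sums $\Psi$ and $X$ \emph{alternate} if their ranks differ by one and the colours alternate at every embedding. This implies that $s=0$ is critical. It is equivalent to the alternation of $X^\vee$ (red) and $\Psi^\vee$ (blue).

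If $\Sigma$ and $X$ are blocks and $s=0$ is critical, then $L(0,\Sigma\times X^\vee)$ is finite. By \cite{JS81}, \cite{Sha81}, and the functional equation,
\begin{equation}\label{E:noncentral}
L(0,\Sigma\times X^\vee)\neq0\quad\text{if }w(\Sigma)-w(X)\neq1 .
\end{equation}
If $w(\Sigma)-w(X)=1$, then $s=0$ is the center, and it is always critical.

Finally, let $\Sigma$ be a pure sum whose blocks are essentially conjugate self-dual for the same $\chi$. Of the two characters $\chi$ and $\chi\eta$ we always take the one for which $s=1$ is critical for $L(s,\Sigma,\As^+\otimes\chi)$, and we set
\[
a(\Sigma)=L(1,\Sigma,\As^+\otimes\chi).
\]
This number is finite and non-zero, by \cite[Corollary 2.5.9]{Mok15} and \cite{Sha81}.

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

\subsection{Auxiliary results}
We first quote a consequence of the doubling method. It is due to Shimura \cite{Shi00} in scalar weight. For vector weights see \cite{Liu21}, \cite{HPSS}, and \cite{HK26}. The case $n=2$ is \cite[Theorem 3.1]{Che23}.

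\begin{thm}\label{T:doubling}
Let $\Theta$ be a cuspidal automorphic representation of ${\rm Sp}_{2n}(\A_F)$ which is a holomorphic discrete series at every real place. There are non-zero numbers $p(\sg\Theta)$, independent of $m$ and $\chi$, such that
\[
L^S(m,\Theta,{\rm std}\otimes\chi)\big/\big(\Lambda_F(m,\chi)^{n+1}\cdot p(\Theta)\big)
\]
is $\Aut(\C)$-equivariant for all finite order $\chi$ and all critical $m\geq1$, except possibly when $F=\Q$, $m=1$, and $\chi^2=1$. Here $S$ is any sufficiently large finite set of places.
\end{thm}

The next four statements are proved in \S\,\ref{S:NV}, \S\,\ref{SS:Asai}, \S\,\ref{SS:CM}, and the appendix, respectively.

\begin{thm}\label{T:NV}
For $N\geq1$ there is a constant $R(N)$, independent of $E$, with the following property. Let $\Sigma_1,\dots,\Sigma_k$ be blocks of weight $w$ and total rank at most $N$. For each $v\mid\infty$ choose $2N+1$ integers at mutual distances greater than $R(N)$. Then there is a block $X$ of weight $w-1$, with these exponents at the $\iota_v$, such that
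\[
L(0,\Sigma_i\times X^\vee)\neq0\qquad(1\leq i\leq k).
\]
Moreover, let $S$ be a finite set of finite places of $F$, split in $E$, above which the $\Sigma_i$ are unramified. Let $u$ be a place of $E$, split over $F$ and not above $S$, and let $\tau$ be a unitary supercuspidal representation of $\GL_{2N+1}(E_u)$. Then we can take $X$ to be a twist, by an algebraic character, of a conjugate self-dual block $X_0$ which is unramified above $S$ and is an unramified twist of $\tau$ at $u$.
\end{thm}

Two pure sums $\Sigma$, $\Sigma^\circ$ are \emph{companions} if they have the same archimedean component and the same central character. For a sum of blocks $X$ such that both values below are critical and non-zero, we put
\[
\rho_\Sigma(X)=\big[L(0,\Sigma\times X^\vee)\big/L(0,\Sigma^\circ\times X^\vee)\big].
\]
The conjugate values are non-zero by (\ref{E:noncentral}) and Theorem \ref{T:cross}. Clearly $\rho_\Sigma$ is multiplicative in $X$. If $\Sigma$ has rank $n$, we call the $n-1$ intervals between its consecutive red points the \emph{gaps}.

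\begin{thm}\label{T:Asai}
For $n,m\geq1$ there is a constant $D(n,m)$, independent of $E$, with the following property. Let $\Sigma$ be a block of rank $n$ and weight $w$. Let $\Sigma^\circ$ be a companion which is a sum of characters, all essentially conjugate self-dual for the same $\chi$ as $\Sigma$. Let $X$ be a pure sum of weight $w-1$ and rank at most $m$ for which $\rho_\Sigma(X)$ is defined. Suppose that at every $\iota_v$ it has exactly $k\in\{0,1\}$ points in each gap, $m_+$ points above all red points, and $m_-$ points below them. Suppose also that two points which are both above, or both below, have distance greater than $D(n,m)$. Then
\[
\rho_\Sigma(X)=[a(\Sigma)/a(\Sigma^\circ)]^k\cdot\beta^{m_+-m_-},
\]
where $\beta:\Aut(\C)\to\C^\times$ depends only on $\Sigma$ and $\Sigma^\circ$.
\end{thm}

\begin{prop}\label{P:CM}
Conjecture \ref{C:main} holds for $m\in{\rm Crit}^+$ if $\Pi$ is of CM-type.
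\end{prop}

\begin{prop}\label{P:tensor}
Let $\Pi$ be non-CM and let $m_0,R\geq1$. There are an imaginary quadratic field $K$, a finite set $S$ of primes split in $K$, and a totally real Galois extension $F'/F$ such that the following holds whenever $F\subset F_1\subset F'$, the extension $F'/F_1$ is solvable, and $E=F_1K$.
\begin{itemize}
\item[(1)] $\Pi$ has a base change $\Pi_1$ to $F_1$. It is cuspidal, non-CM, and unramified above $S$.
\item[(2)] For each odd $m$ with $3\leq m\leq m_0$ there are a place $u$ of $E$, split over $F_1$ and not above $S$, and a unitary supercuspidal representation $\tau$ of $\GL_m(E_u)$ with the following property. Let $X_0$ be a conjugate self-dual block of rank $m$, unramified above $S$ and an unramified twist of $\tau$ at $u$. Suppose that the mutual distances of its exponents at each embedding lie in $[\max_v\kappa_v,R]$. Then there is a block whose Satake parameters are almost everywhere those of ${\rm BC}_E(\Pi_1\ab^{1/2})\otimes X_0$.
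\end{itemize}
\end{prop}

We now start the proof of Theorem \ref{T:main}. Let $m\in{\rm Crit}^-$. The symmetric powers of $\Pi$ are automorphic \cite{NT}. The functional equation and the local computations \cite[Lemmas A.2 and A.3]{Che23} give
\[
L_n(m,\Pi,\chi)\sim\Lambda_F(m,\chi)^{2n+1}\cdot\tpi^{-(n+1)d}\cdot L_n(1-m,\Pi,\chi^{-1}).
\]
Since $\Lambda_F(m,\chi)\Lambda_F(1-m,\chi^{-1})\sim\tpi^d$, it is enough to treat ${\rm Crit}^+$. By Proposition \ref{P:CM} we may assume that $\Pi$ is non-CM. Its symmetric powers are then cuspidal \cite{NT}, so $L_n(m,\Pi,\chi)\neq0$ for $m\geq1$. We must show that
\[
\Delta_n(\Pi,\chi,m)=\big[L_n(m,\Pi,\chi)\cdot\Lambda_F(m,\chi)^{-n-1}\cdot\Omega(\Pi)^{-n(n+1)/2}\big]
\]
is trivial. By Sturm and Im (see \cite[Theorem 3.3-(3)]{Che23}),
\begin{equation}\label{E:Sturm}
L_1(1,\Pi,1)\sim\tpi^{2d}\cdot\Omega(\Pi).
\end{equation}
The representation $\Sym^{2n}\Pi\otimes\omega^{-n}$ is a simple generic parameter for ${\rm Sp}_{2n}$. By \cite[Theorem 1.5.2]{Art13}, every member of its packet is discrete automorphic. The members that are holomorphic at infinity are tempered there, hence cuspidal. So by Theorem \ref{T:doubling}, $\Delta_n(\Pi,\chi,m)$ has a value $\Delta_n(\Pi)$ independent of $(\chi,m)$, apart from the excluded case over $\Q$.

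\subsection{Case $F\neq\Q$}
Put $\kappa=\max_v\kappa_v$ and $m_0=14n+3$. Fix an integer $D$ such that $D-4n\kappa$ exceeds $R(N)$ for all $N\leq7n+1$ and exceeds $D(j,nm_0)$ for all $j\leq n+1$. Apply Proposition \ref{P:tensor} with $R=nm_0D$.

By Brauer's theorem, $1=\sum_jn_j\Ind_{F_j}^F\psi_j$ with $F'/F_j$ solvable and $\psi_j$ a character of ${\rm Gal}(F'/F_j)$. The $\psi_j$ are totally even. If $\Pi_j$ is the base change to $F_j$, then
\[
L_n(m,\Pi,\chi)=\prod_jL_n(m,\Pi_j,\psi_j\cdot\chi\circ\Nm_{F_j/F})^{n_j},
\]
and all factors are non-zero. We have $\Delta_1(\Pi)=\Delta_1(\Pi_j)=1$ by (\ref{E:Sturm}). So the case $n=1$ of this identity and (\ref{E:inductive}) give $\Omega(\Pi)\sim\prod_j\Omega(\Pi_j)^{n_j}$. Hence $\Delta_n(\Pi)=\prod_j\Delta_n(\Pi_j)^{n_j}$. We may therefore replace $(F,\Pi)$ by $(F_j,\Pi_j)$, and assume that Proposition \ref{P:tensor}-(2) holds over $E=FK$.

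Let $B_1={\rm BC}_E(\Pi\ab^{1/2})$. It is a block of weight $w_1={\sf w}+1$ with central character $\delta=(\omega\ab)\circ\Nm$. Write its exponents at $\iota_v$ as $c_v$ and $c_v+k_v$, where $k_v=\kappa_v-1$. By \cite[Lemma 4.1.4]{CHT08} there is a character $\xi_1$ of $E$, unramified above $S$, with exponents $c_v+k_v$ and $\xi_1\xi_1^c=\delta$. Put $\xi_2=\xi_1^c$. Let $\Pi^\circ$ be the CM form with ${\rm BC}_E(\Pi^\circ\ab^{1/2})=\xi_1\boxplus\xi_2$. The block $B_j=\Sym^jB_1$ has the companion
\[
B_j^\circ=\boxplus_{i=0}^j\,\xi_1^i\xi_2^{j-i}.
\]
Decomposing the symmetric and exterior squares of $\Sym^j$ gives $a(B_j)=L(1,\eta)\prod_{i=1}^jL_i(1,\Pi,\eta^{i+1})$, and likewise for $\Pi^\circ$. Thus
\begin{equation}\label{E:alpha}
\phi_j:=[a(B_j)/a(B_j^\circ)]=\alpha_1\cdots\alpha_j,\qquad \alpha_i:=\big[L_i(1,\Pi,\eta^{i+1})/L_i(1,\Pi^\circ,\eta^{i+1})\big].
\end{equation}
Twisting $B_j$ and $B_j^\circ$ by $\delta$ does not change $\phi_j$. We claim that
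\begin{equation}\label{E:recursion}
\phi_j\cdot\phi_{j-2}=\phi_{j-1}^2\cdot\phi_1^{\,j}\qquad(2\leq j\leq n).
\end{equation}

Fix $j$, and put $\mu_i=\xi_1^i\xi_2^{j-1-i}$ for $0\leq i\leq j-1$. Consider the blocks
\begin{equation}\label{E:list}
B_j,\quad B_{j-2}\delta,\quad B_{j-1}\xi_1,\quad B_{j-1}\xi_2,\quad B_1\mu_i\ \ (0\leq i\leq j-1),\quad \xi_1^i\xi_2^{j-i}\ \ (0\leq i\leq j).
\end{equation}
They have weight $jw_1$ and total rank $7j+1$. For $1\leq r\leq j$, Theorem \ref{T:NV} gives a block $X_r$ of weight $jw_1-1$ and rank $14j+3$ whose central values against all of (\ref{E:list}) are non-zero, and whose points at $\iota_v$ are
\[
jc_v+(r-1)k_v+\tfrac12\qquad\text{and}\qquad jc_v+\tfrac12\pm(r+jt)D\quad(0\leq t\leq7j).
\]
We call the first of these the \emph{near point}. We impose the local conditions of Proposition \ref{P:tensor}-(2), so that $B_1^\vee\otimes X_r$ is a block.

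Apply Theorem \ref{T:cross} to $B_{j-1}$, $B_{j-1}^\circ$ and to $B_1^\vee\otimes X_r$, $X_r\xi_1^{-1}\boxplus X_r\xi_2^{-1}$. The four values are products of values from (\ref{E:list}), so they are non-zero. Using $B_{j-1}\otimes B_1=B_j\boxplus B_{j-2}\delta$ and its analogue for $\Pi^\circ$, we obtain
\begin{equation}\label{E:key}
\rho_{B_j}(X_r)\cdot\rho_{B_{j-2}\delta}(X_r)=\rho_{B_{j-1}}(X_r\xi_1^{-1})\cdot\rho_{B_{j-1}}(X_r\xi_2^{-1})\cdot\prod_{i=0}^{j-1}\rho_{B_1}(X_r\mu_i^{-1}).
\end{equation}
Take the product over $r$, put $X=\boxplus_rX_r$, and apply Theorem \ref{T:Asai} to each term. Half of the points other than the near points lie above all red points, and half lie below. So only the near points matter.
\begin{itemize}
\item The red points of $B_j$ are $jc_v+ik_v$ for $0\leq i\leq j$, and each gap contains one near point. Hence $\rho_{B_j}(X)=\phi_j$.
\item For $B_{j-2}\delta$ each gap contains one near point, one lies above, and one lies below. Hence $\rho_{B_{j-2}\delta}(X)=\phi_{j-2}$.
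\item Both $X\xi_1^{-1}$ and $X\xi_2^{-1}$ have one near point in each gap of $B_{j-1}$. The remaining one lies below for $\xi_1$ and above for $\xi_2$. The product of the two terms is $\phi_{j-1}^2$.
\item The near point of $X_r\mu_i^{-1}$ is $c_v+(r-1-i)k_v+\frac12$. It lies in the gap of $B_1$ if $i=r-1$, above if $i<r-1$, and below if $i>r-1$. The product over all $r$ and $i$ is $\phi_1^{\,j}$.
\end{itemize}
This proves (\ref{E:recursion}). By (\ref{E:alpha}) it says that $\alpha_j=\alpha_{j-1}\alpha_1^j$, so $\alpha_n=\alpha_1^{n(n+1)/2}$. By (\ref{E:Sturm}), $\alpha_1=[\Omega(\Pi)/\Omega(\Pi^\circ)]$. Therefore $\Delta_n(\Pi)=\Delta_n(\Pi^\circ,\eta^{n+1},1)$, which is trivial by Proposition \ref{P:CM}.

\subsection{Case $F=\Q$}
We use the base change argument of \cite[\S\,3.2]{Che23}. Let $L/\Q$ be totally real and cyclic of degree $r\in\{2,3\}$, and let $\psi$ generate its character group. By loc.\,cit., $\Omega({\rm BC}_L(\Pi))\sim\Omega(\Pi)^r$. The theorem over $L$ and (\ref{E:inductive}) then give
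\[
\prod_{i=0}^{r-1}\Delta_n(\Pi,\chi\psi^i,m)=1 .
\]
Taking $\chi$ of large order, we get $\Delta_n(\Pi)^2=\Delta_n(\Pi)^3=1$, so $\Delta_n(\Pi)=1$. If $\chi^2=1$ and $m=1$, take $r=3$. The factors with $i=1,2$ are trivial, hence so is the factor with $i=0$. Theorem \ref{T:main} follows. \qed

\section{Whittaker periods for isobaric sums}\label{S:periods}

\subsection{Definition of the periods}
Let $G=\GL_N$ over $E$, let $\mathfrak g$ be the Lie algebra of $G(E_\infty)$, and put
\[
K_N=\R_{>0}\cdot\prod_{v\mid\infty}{\rm U}(N),\qquad \mathcal S_N=G(E)\backslash G(\A_E)/K_N,\qquad b_N=dN(N-1)/2 .
\]
Let $\Psi=\boxplus_i\Psi_i$ be admissible of rank $N$, with its blocks ordered by decreasing weight. Put $\widetilde\Psi=\Psi\ab^{(1-N)/2}$. Let $M$ be the irreducible algebraic representation of $G(E_\infty)$ whose dual has the infinitesimal character of $\widetilde\Psi_\infty$. We write $\W(\cdot)$ for Whittaker models. As in \cite[\S\,4]{Che23}, there are $\sigma$-linear $G(\A_{E,f})$-equivariant maps
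\[
T_\sigma:H^*(\mathcal S_N,M)\to H^*(\mathcal S_N,\sg M),\qquad t_\sigma:\W(\widetilde\Psi_f)\to\W(\sg\widetilde\Psi_f).
\]
The second is $t_\sigma W(g)=\sigma(W({\rm diag}(u_\sigma^{1-N},\dots,u_\sigma^{-1},1)g))$, where $u_\sigma\in\widehat\Z^\times$ is the cyclotomic character of $\sigma$.

\begin{lemma}\label{L:Eis}
The induced representation $\widetilde\Psi$ is irreducible, and Eisenstein series realize it as a globally generic space of automorphic forms. The space $H^{b_N}(\mathfrak g,K_N;\widetilde\Psi_\infty\otimes M)$ is a line. A generator of this line gives an isomorphism $\mathcal F_\Psi$ from $\W(\widetilde\Psi_f)$ onto the generalized eigenspace of $H^{b_N}(\mathcal S_N,M)$ for the unramified Hecke eigenvalues of $\widetilde\Psi$.
\end{lemma}

\begin{proof}
Irreducibility follows from (A1) at the archimedean places, and from (A2) and temperedness at the finite places. By (A1), no block is a twist of another by a power of $\ab$. Our point lies in the closed positive chamber, so the Eisenstein series are holomorphic there \cite{MW89}. Their Whittaker coefficients are products of Jacquet integrals, and the unramified part is $\prod_{i<j}L^S(1,\Psi_i\times\Psi_j^\vee)^{-1}\neq0$.

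By (A1), the Weyl elements that order the exponents at $\iota_v$ and at $\bar\iota_v$ have total length $N(N-1)/2$. By \cite[III.3.3]{BW00}, the cohomology of $\widetilde\Psi_\infty\otimes M$ therefore starts in degree $b_N$, where it is a line. There are no residues, so the automorphic forms with the cuspidal support of $\widetilde\Psi$ are the derivatives of our Eisenstein series \cite[\S\,1]{FS98}. They form the representation induced from the cuspidal datum tensored with a symmetric algebra. The symmetric algebra has cohomology only in degree $0$. So by \cite[III.3.3]{BW00} again, the cohomology of this space in degree $b_N$ is that of $\widetilde\Psi$. It is the whole generalized eigenspace by \cite[Theorem 18]{Fra98} and the classification theorem of \cite{JS81}.
\end{proof}

Fix one generator in $H^{b_N}(\mathfrak g,K_N;\W(\widetilde\Psi_\infty)\otimes M)$ for each isomorphism class of $\Psi_\infty$. By Lemma \ref{L:Eis} and Schur's lemma, there is a function $\p(\Psi):\Aut(\C)\to\C^\times$ such that
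\[
T_\sigma\circ\mathcal F_\Psi=\p(\Psi)(\sigma)\cdot\mathcal F_{\sg\Psi}\circ t_\sigma .
\]
If $\Psi$ is cuspidal, this is the class $[p^b(\widetilde\Psi)]$ of the bottom degree Whittaker period in \cite[\S\,4.3]{Che23}, up to a function that depends only on $\Psi_\infty$.

\subsection{Period relation for isobaric sums}
The following is a variant of the period relations in \cite[\S\,2]{GL21} and \cite{Che26}.

\begin{prop}\label{P:isobaric}
Let $\Sigma$ and $Y$ be pure sums with $w(\Sigma)>w(Y)$ such that $\Psi=\Sigma\boxplus Y$ is admissible. Then
\[
\p(\Psi)=C\cdot[L(1,\Sigma\times Y^\vee)]\cdot\p(\Sigma),
\]
where the function $C$ depends only on $Y$, on $\Sigma_\infty$, and on the central character of $\Sigma$.
\end{prop}

\begin{proof}
Let $n$ and $n'$ be the two ranks, and let $Q$ be the standard parabolic subgroup of type $(n,n')$. Then $\widetilde\Psi_f$ is the unnormalized induction $I$ of $\W(\widetilde\Sigma_f)\otimes\W(\widetilde Y_f\ab^{-n})$ from $Q$. The maps $t_\sigma$ on the two factors induce a $\sigma$-linear map $s_\sigma$ from $I$ to its conjugate. Let $\mathcal F':I\to H^{b_N}(\mathcal S_N,M)$ be given by Eisenstein series, with a generator at infinity that depends only on $\Sigma_\infty$ and $Y_\infty$.

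Restrict $\mathcal F'(f)$ to the face of $Q$ in the Borel--Serre boundary. The cohomology of this face is induced from that of $\mathcal S_n\times\mathcal S_{n'}$, with coefficients given by Kostant's theorem \cite[\S\,4.2]{HR20}. This description commutes with $\sigma$ up to factors that depend only on $M$ and $\sigma$. The restriction is represented by the constant term along $Q$, and one summand of the constant term is $f$ itself. The other summands distribute the blocks differently between the two factors of the Levi subgroup, so they have different Hecke eigenvalues. Project to the eigenvalues of $f$. By \cite[III.3.3]{BW00}, the result is a non-zero archimedean constant times the image of $f$ under the map induced by $\mathcal F_\Sigma\otimes\mathcal F_{Y\ab^{-n}}$. Hence
\[
T_\sigma\circ\mathcal F'=C_1(\sigma)\cdot\p(\Sigma)(\sigma)\cdot\mathcal F'\circ s_\sigma,
\]
where $C_1$ depends only on $Y$ and $\Sigma_\infty$.

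On the other hand, $\mathcal F'=\mathcal F_\Psi\circ J$ up to an archimedean constant, where $J=\prod_{v\nmid\infty}J_v$ is the Jacquet integral. Each $J_v$ is a stable integral, and so is given by a finite sum. The matrix in the definition of $t_\sigma$ differs from the matrices for the two factors by a central element of the Levi subgroup. So $t_\sigma J_v$ and $J_vs_\sigma$ differ by values of the central characters of $\Sigma_v$ and $Y_v$ at powers of $u_\sigma$. At almost all $v$, the map $J_v$ sends the normalized spherical vector to $L(1,\Sigma_v\times Y_v^\vee)^{-1}$ times the normalized spherical Whittaker function. Thus
\[
t_\sigma\circ J=C_2(\sigma)\cdot[L(1,\Sigma\times Y^\vee)](\sigma)^{-1}\cdot J\circ s_\sigma,
\]
where $C_2$ depends only on the ranks and the central characters. The two displayed formulas give the result.
\end{proof}

\section{Algebraicity of the Rankin--Selberg $L$-functions for isobaric sums}\label{S:RS}

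\subsection{Statement}
For cuspidal representations the next theorem is due to Raghuram \cite{Rag16}. In \cite{GL21} and \cite{Che26} the smaller representation may be isobaric. We need both to be.

\begin{thm}\label{T:RS}
Let $\Psi$ and $\Psi'$ be admissible of ranks $N$ and $N-1$, and suppose that $\Psi$ and $\Psi'^\vee$ alternate. Assume that $w(\Psi_i)+w(\Psi'_j)\notin\{0,2\}$ for all blocks $\Psi_i$ of $\Psi$ and $\Psi_j'$ of $\Psi'$. Then
\[
\sigma(L(0,\Psi\times\Psi'))=\big(C\cdot\p(\Psi)\cdot\p(\Psi')\big)(\sigma)\cdot L(0,\sg\Psi\times\sg\Psi'),
\]
where $C:\Aut(\C)\to\C^\times$ depends only on $\Psi_\infty$, $\Psi'_\infty$, and the restriction to $\widehat\Z^\times$ of the central character of $\Psi'$.
\end{thm}

Embed $H=\GL_{N-1}$ in the upper left corner of $G=\GL_N$, and let $P\subset G$ be the mirabolic subgroup. The value in question is $L(s_0,\widetilde\Psi\times\widetilde\Psi')$ with $s_0=N-\frac32$. Let $Z_v^\circ$ be the local zeta integral of \cite{JPSS83} divided by the local $L$-factor and evaluated at $s_0$. It is a non-zero bilinear form. Put $Z^\circ=\prod_{v\nmid\infty}Z_v^\circ$.

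\subsection{Test vectors}
We choose vectors on which the global integral converges. Vectors with compact support in a Kirillov model are a familiar tool in converse theorems, and we use them at two places. Call a maximal parabolic subgroup of $G$ \emph{adapted} if it is the stabilizer of a subspace $V$ with $V\subset E^{N-1}$ or $e_N\in V$.

\begin{lemma}\label{L:test}
There are a neat open compact subgroup $K_f\subset G(\A_{E,f})$, a character $\theta$ of $K_f$, a $\theta$-eigenvector $W\in\W(\widetilde\Psi_f)$, and $W'\in\W(\widetilde\Psi'_f)$ such that $Z^\circ(W,W')\neq0$ and the following holds. If $U$ is the unipotent radical of an adapted parabolic subgroup and $h\in H(\A_{E,f})$, then $\theta$ is non-trivial on $K_f\cap h^{-1}U(\A_{E,f})h$. If $V\subset E^{N-1}$, this holds for all $h\in P(\A_{E,f})$.
\end{lemma}

\begin{proof}
Take a finite place $u$ at which everything is unramified, with ring of integers $\mathfrak o$ and uniformizer $\varpi$. Let $\psi$ be an additive character of conductor $\mathfrak o$, and let $e$ be the nilpotent matrix with $ee_i=e_{i+1}$ for $i<N$ and $ee_N=0$. Put
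\[
K_u=1+\varpi^m{\rm M}_N(\mathfrak o),\qquad\theta_u(1+x)=\psi(\varpi^{-2m}{\rm tr}(ex)).
\]
For large $m$, the generic representation $\widetilde\Psi_u$ contains a $\theta_u$-eigenvector \cite{Rod75}.

Let $0\neq V\subset E_u^{N-1}$, and let $U$ be the unipotent radical of its stabilizer. If $\theta_u$ were trivial on $K_u\cap U$, then $e$ would preserve the reduction of $V\cap\mathfrak o^N$ modulo $\varpi$. This is impossible, because every non-zero $e$-stable subspace contains $e_N$. The group $P(E_u)$ permutes these subspaces $V$, so all $P(E_u)$-conjugates of $(K_u,\theta_u)$ have the same property.

The $P(E_u)$-translates of the eigenvector span a non-zero $P(E_u)$-submodule of the Kirillov model. It therefore contains all functions of compact support modulo the maximal unipotent subgroup \cite{BZ77}. The zeta integral does not vanish identically on these functions. The local $L$-factor has no pole at $s_0$, since $w(\Psi_i)+w(\Psi_j')\neq0$. So after conjugating $(K_u,\theta_u)$ in $P(E_u)$, we find an eigenvector $W_u$ with $Z_u^\circ(W_u,\cdot)\neq0$.

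At a second place $u'$, apply the same argument to the contragredients at $1-s_0$, using $w(\Psi_i)+w(\Psi_j')\neq2$. Transport the result by $g\mapsto{}^tg^{-1}$. By the local functional equation, this gives $K_{u'}$, $\theta_{u'}$, and $W_{u'}$ that work for the subspaces containing $e_N$. At the other places take any vectors with $Z_v^\circ\neq0$, spherical almost everywhere, and take $\theta$ trivial.
\end{proof}

Let $\mathcal S=\mathcal S_N/K_f$, and let $\mathcal L$ be the local system on $\mathcal S$ attached to $M$ and $\theta$. Let $\mathcal Y$ be the quotient of $H(E)\backslash H(\A_E)$ by $\prod_{v\mid\infty}{\rm U}(N-1)$ and a small open compact subgroup. It is an orientable manifold of dimension $b_N+b_{N-1}$, and the natural map $j:\mathcal Y\to\mathcal S$ is proper.

\begin{lemma}\label{L:decay}
If a function $\varphi$ on $G(E)\backslash G(\A_E)$ has uniform moderate growth, a central character on $\R_{>0}$, and is a $\theta$-eigenvector, then it is rapidly decreasing on $H(E)\backslash H(\A_E)$, in the central direction as well.
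\end{lemma}

\begin{proof}
Let $h$ lie in a Siegel set of $H$, with torus part ${\rm diag}(a_1,\dots,a_{N-1})$. Insert $1$ into the list $a_1,\dots,a_{N-1}$ according to its size. This defines a Borel subgroup of $G$ such that $h$ lies in a Siegel set for it, and all maximal parabolic subgroups containing it are adapted. Some simple root of this Borel subgroup is bounded below by a positive power of $\max_ia_i^{\pm1}$. By Lemma \ref{L:test}, the constant term of $\varphi$ along the corresponding maximal parabolic subgroup vanishes at $h$. Now apply \cite[Lemma I.2.10]{MW95}.
\end{proof}

\subsection{Rationality of the restriction}

\begin{lemma}\label{L:lift}
There is a map $j^!:H^*(\mathcal S,\mathcal L)\to H_c^*(\mathcal Y,j^*\mathcal L)$, compatible with all $\sigma\in\Aut(\C)$, with the following property. Let $\alpha$ be a closed $\mathcal L$-valued form of uniform moderate growth on $\mathcal S$. Let $\alpha'$ be a closed form of complementary degree and moderate growth on $\mathcal Y$, with values in the dual of $j^*\mathcal L$. Then the Poincar\'e pairing of $j^!\alpha$ with $\alpha'$ equals $\int_{\mathcal Y}j^*\alpha\wedge\alpha'$.
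\end{lemma}

\begin{proof}
Let $i:\mathcal S\to\widehat{\mathcal S}$ be the reductive Borel--Serre compactification. Let $\mathcal B$ be the closed set of boundary points in the closure of $j(\mathcal Y)$. By the proof of Lemma \ref{L:decay}, a point of $\mathcal B$ lies in the stratum attached to some $h\in H(\A_{E,f})$ and to a parabolic subgroup $Q$ contained in an adapted one. The stalk of $Ri_*\mathcal L$ at this point is the cohomology of $\Gamma=U_Q(E)\cap hK_fh^{-1}$ with coefficients in $M$ twisted by the character that $\theta$ induces. This character is non-trivial, by Lemma \ref{L:test} and strong approximation for $U_Q$. By Nomizu's theorem, $\Gamma$ and the kernel of the character have the same cohomology with coefficients in $M$. Hence the stalk is zero. We define $j^!$ as the composite
\[
H^*(\mathcal S,\mathcal L)=H^*(\widehat{\mathcal S},Ri_*\mathcal L)\xleftarrow{\ \sim\ }H^*(\widehat{\mathcal S},\mathcal B;Ri_*\mathcal L)\longrightarrow H_c^*(\mathcal Y,j^*\mathcal L).
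\]
It is functorial in the sheaf $\mathcal L$, so it is compatible with $\sigma$.

The special differential forms of \cite[\S\,13]{GHM94} form a complex of fine sheaves on $\widehat{\mathcal S}$ representing $Ri_*\mathcal L$. (Apply loc.\,cit. at the level $\ker\theta$ and take $\theta$-eigenspaces.) Near the stratum of $Q$, such a form is invariant under $U_Q(E_\infty)$ and under the geodesic action. It therefore has uniform moderate growth, and it vanishes near $\mathcal B$. Let $\alpha_0$ be a special form cohomologous to $\alpha$. Then $j^*\alpha_0$ has compact support and represents $j^!\alpha$. Forms of uniform moderate growth compute the cohomology of $\mathcal S$ \cite{Bor83}, so $\alpha-\alpha_0=d\gamma$ for such a form $\gamma$. By Lemma \ref{L:decay}, $j^*\gamma$ and $j^*d\gamma$ are rapidly decreasing. Stokes' theorem gives $\int_{\mathcal Y}j^*(\alpha-\alpha_0)\wedge\alpha'=0$.
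\end{proof}

\begin{proof}[Proof of Theorem \ref{T:RS}]
Let $M'$ be the coefficient module of $\Psi'$. Alternation is the branching condition for a non-zero $H$-equivariant pairing of $M$ and $M'$ into the algebraic character matching $|\det|^{s_0-1/2}$. We choose it over $\Q$ at each embedding. With $W$ and $W'$ as in Lemma \ref{L:test}, let $\langle W,W'\rangle$ be the Poincar\'e pairing of $j^!\mathcal F_\Psi(W)$ with the product of $\mathcal F_{\Psi'}(W')$ and the rational degree zero class of $|\det|^{s_0-1/2}$. Lemma \ref{L:lift} gives
\begin{equation}\label{E:pairing}
\sigma(\langle W,W'\rangle)=\big(\p(\Psi)\p(\Psi')\big)(\sigma)\cdot\langle t_\sigma W,t_\sigma W'\rangle .
\end{equation}
It also shows that $\langle W,W'\rangle$ is a finite sum of integrals
\[
\int_{H(E)\backslash H(\A_E)}\varphi(h)\varphi'(h)|\det h|^{s-1/2}\,dh
\]
at $s=s_0$, where $\varphi$ is a $\theta$-eigenvector. These integrals are entire in $s$ by Lemma \ref{L:decay}. By the last assertion of Lemma \ref{L:test}, all constant terms of $\varphi$ along standard parabolic subgroups vanish on $P(\A_E)$. So $\varphi|_{P(\A_E)}$ has the same Whittaker expansion as a cusp form, and the integrals unfold in the usual way for ${\rm Re}(s)$ large. Hence
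\[
\langle W,W'\rangle=Z_\infty\cdot L(0,\Psi\times\Psi')\cdot Z^\circ(W,W'),
\]
where $Z_\infty$ is the archimedean modular symbol, which depends only on $\Psi_\infty$ and $\Psi'_\infty$. It is non-zero for every balanced pair of generic cohomological representations, by Jin--Liu--Sun \cite{JLS25}; the essentially tempered case is due to Sun \cite{Sun17}. The same formula holds for the conjugate data, since $\sigma\circ\theta$ also satisfies Lemma \ref{L:test}. Finally, a change of variables shows that $\sigma(Z^\circ(W,W'))$ and $Z^\circ(t_\sigma W,t_\sigma W')$ differ by the value of the central character of $\sg\Psi'$ at $u_\sigma^{\pm1}$ (cf.\,\cite{Rag16}). Substituting into (\ref{E:pairing}) proves the theorem.
\end{proof}

\section{Non-vanishing of central $L$-values}\label{S:NV}

We prove Theorem \ref{T:NV} by pairing a Poincar\'e series with an Eisenstein series. The use of Poincar\'e series to produce cusp forms with a non-zero period is classical; see for example \cite{PSP08}.

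\subsection{Reduction to a period}
After removing repetitions and adding characters, we may assume that the $\Sigma_i$ are distinct and have total rank $N$. Choose an algebraic character $\lambda$ of weight $w-1$, unramified above $S$, and put $\Sigma_i'=\Sigma_i\lambda^{-1}\ab^{-1/2}$. These representations are unitary. Multiply $\lambda$ by $\epsilon\circ\Nm$, where $\epsilon$ has finite order, is unramified at $S$, and has ramified square at a place where everything else is unramified. Then the $2k$ representations $\Sigma_i'$ and $(\Sigma_i')^{c,\vee}$ are pairwise distinct.

In this section $H\subset G$ are the quasi-split unitary groups for $E/F$ in $2N$ and $2N+1$ variables. Let $I$ be the representation of $H(\A_F)$ unitarily induced from $\Sigma_1'\otimes\cdots\otimes\Sigma_k'$. The Eisenstein series $\mathcal E(\varphi)$, for $\varphi\in I$, is holomorphic at this unitary point. The map $\mathcal E$ is injective, because the summands of the constant term belong to distinct cuspidal representations of Levi subgroups.

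We will find a cuspidal representation $\Theta$ of $G(\A_F)$ such that
\begin{equation}\label{E:period}
\int_{H(F)\backslash H(\A_F)}\vartheta(h)\,\mathcal E(\varphi)(h)\,dh\neq0\quad\text{for some }\vartheta\in\Theta,\ \varphi\in I .
\end{equation}
It will be a discrete series with prescribed infinitesimal character at each real place, unramified at $S$, and an unramified twist of $\tau^\vee$ at $u$.

This suffices. By \cite[Theorem 2.5.2]{Mok15} and the condition at $u$, the base change of $\Theta$ is cuspidal. Write it as $X_0^\vee$. Beuzart-Plessis and Chaudouard \cite[Theorem 1.2.3.1]{BPC} prove the Gan--Gross--Prasad conjecture for Eisenstein series whose inducing representations and their conjugate duals are pairwise distinct. So (\ref{E:period}) implies
\[
\prod_iL(\tfrac12,\Sigma_i'\times X_0^\vee)\cdot L(\tfrac12,(\Sigma_i')^{c,\vee}\times X_0^\vee)\neq0 .
\]
Each factor is finite. We take $X=X_0\lambda$, with the infinitesimal character chosen to give the required exponents.

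\subsection{Local test functions}
We choose $f=\prod_vf_v$ on $G(\A_F)$ such that each operator $I_v(f_v|_{H(F_v)})$ is non-zero.

Let $v$ be real. Consider the prescribed discrete parameter together with the tempered parameter of $I_v$. By \cite[Theorems 12.4.1 and 7.2.1]{BP20}, their Vogan packet contains a member, on some relevant pair of unitary groups, for which the integral of matrix coefficients over the smaller group is not identically zero. The parameter of $I_v$ factors through the Siegel Levi subgroup. So the smaller group is ${\rm U}(N,N)$, and its packet consists of the constituents of $I_v$. We may therefore take for $f_v$ a $K$-finite matrix coefficient of a discrete series of $G(F_v)$ with the prescribed infinitesimal character.

At the place below $u$, the groups are $\GL_{2N}\subset\GL_{2N+1}$, and the integral of matrix coefficients is non-zero for every tempered pair \cite[Proposition 4.10]{Zha14}. We take a coefficient of $\tau^\vee$, cut off to a suitable fibre of $|\det|$. It has compact support.

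At the remaining places, $f_v$ is the characteristic function of an open compact subgroup whose intersection with $H(F_v)$ has a fixed vector in $I_v$. We take this subgroup hyperspecial for $v\in S$ and for almost all $v$.

Since $\mathcal E$ is injective, there are $\varphi\in I$ and $h_0\in H(\A_F)$ with $\mathcal E(I(f|_H)\varphi)(h_0)\neq0$. Replace $f$ by its left translate by $h_0$. Then
\begin{equation}\label{E:main term}
\int_{H(\A_F)}f(h)\,\mathcal E(\varphi)(h)\,dh\neq0 .
\end{equation}

\subsection{The Poincar\'e series}
We claim that, if $R(N)$ is large enough in terms of $N$ alone, then
\begin{equation}\label{E:converge}
\int_{H(F)\backslash H(\A_F)}\sum_{\gamma\in G(F)}|f(\gamma h)|\cdot|\mathcal E(\varphi)(h)|\,dh<\infty .
\end{equation}
In a Witt basis put $\Vert g\Vert=\prod_x\max_{i,j}|g_{ij}|_x$, where $x$ runs over the places of $E$. An element $h$ of a Siegel set of $H$ lies in $a\mathcal C$, where $\mathcal C$ is a fixed compact set and $a$ is diagonal with entries in the diagonally embedded $\R_{>0}$. The cuspidal exponents of $\mathcal E(\varphi)$ are unitary. So $|\mathcal E(\varphi)(h)|\ll\Vert a\Vert^{B}$ with $B$ depending only on $N$ \cite[Lemma I.4.1]{MW95}.

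Given $A$, the coefficients of a discrete series of ${\rm U}(N+1,N)$ are $O(\Vert g\Vert^{-A})$ once its infinitesimal character is far enough from the walls \cite{TV72}. The product formula gives $\Vert\gamma a\Vert\geq\Vert a\Vert=\Vert a^{-1}\Vert$, and hence $\Vert\gamma\Vert\ll\Vert\gamma a\Vert^2$. Therefore
\[
\sum_\gamma|f(\gamma h)|\ll\Vert a\Vert^{-A/2}\sum_\gamma\Vert\gamma\Vert^{-A/4},
\]
where the last sum is over those $\gamma$ whose finite part lies in a fixed compact set. It converges if $\Vert g\Vert^{-A/4}$ is integrable on $G(F_\infty)$. That integral is a product over the real places, so this condition on $A$ involves only $N$. If also $A\geq2B$, the integrand in (\ref{E:converge}) is bounded. This proves the claim.

Now fix a finite place $v_0\notin S$, not below $u$. Replace $f_{v_0}$ by the characteristic functions of a decreasing sequence of open compact subsets of its support, whose intersection is ${\rm supp}(f_{v_0})\cap H(F_{v_0})$. By (\ref{E:converge}) and dominated convergence, the integral of $\sum_\gamma f(\gamma h)$ against $\mathcal E(\varphi)$ tends to the contribution of the terms $\gamma\in H(F)$. That contribution is (\ref{E:main term}). So the integral is non-zero for some member of the sequence.

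For this $f$, the series $\sum_\gamma f(\gamma g)$ is an automorphic form on $G$. It is cuspidal because of the choice at $u$. It is a finite sum of vectors in irreducible cuspidal representations, all of which have the required local components. One of them satisfies (\ref{E:period}). Theorem \ref{T:NV} follows. \qed

\section{Algebraicity of cross ratios}\label{S:cross}

We use the following remark to check alternation. For a red block of weight $w$ or a blue block of weight $w-1$, passing from $\iota_v$ to $\bar\iota_v$ moves a point $x$ to $w-x$. If the weight is lowered by $t$, the point moves to $w-x-t$. So alternation at $\iota_v$ implies alternation at $\bar\iota_v$, and (A1), provided that the points of the blocks with lowered weight are far enough from their neighbours.

\subsection{Proof of Theorem \ref{T:cross}}
Choose an integer $R$ such that all points of the $\Sigma_i$ and $X_j$ at all $\iota_v$ lie in $[-R,R]$. We add blocks until, at each $\iota_v$, every integer in this interval is red and every half-integer is blue. The number of missing points of each colour is the same for all $v$.

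For each $k$, Theorem \ref{T:NV} gives a block $Z_k$ of weight $w-1$ with non-zero central values against $\Sigma_1$ and $\Sigma_2$. We put one of its points at the $k$-th missing blue position and the others far above $R$. Next apply Theorem \ref{T:NV} to the duals of the blocks of $X_1$, $X_2$, and all $Z_k$. This gives blocks $Y_k$ of weight $w$ with non-zero central values against all of these. We put one point of $Y_k$ at the $k$-th missing red position and the others far above $R$.

Above $R$ we use the same points for all $v$. We make the colours alternate there, ending with red, by inserting red characters of weight $w-2T$ and blue characters of weight $w-1-4T$. All ranks are bounded before the far points are chosen. So we can first fix $T$ larger than the total rank, and then spread the far points as widely as we need.

Let $Y$ and $Z$ be the sums of all the added red and blue blocks. Then $\Sigma_i\boxplus Y$ and $X_j\boxplus Z$ are admissible and alternate. All differences between a red weight and a blue weight are odd, so Theorem \ref{T:RS} applies to the product
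\[
L_{ij}\cdot L(0,\Sigma_i\times Z^\vee)\cdot L(0,Y\times X_j^\vee)\cdot L(0,Y\times Z^\vee).
\]
The last three factors are non-zero, by construction and (\ref{E:noncentral}). If $L_{ij}\neq0$, the theorem shows that the conjugates of all four factors are non-zero. Applying this also to the conjugate data and $\sigma^{-1}$ proves the first assertion.

If $L_{12}L_{21}\neq0$, the conjugates of the last three factors are therefore non-zero for all $i$ and $j$. Theorem \ref{T:RS} then gives $\sigma(L_{ij})=x_i(\sigma)y_j(\sigma)L_{ij}^\sigma$, with non-zero $x_i$ independent of $j$ and non-zero $y_j$ independent of $i$. These factors cancel in the cross ratio. \qed

\subsection{Central values and Whittaker periods}

\begin{prop}\label{P:position}
Let $\Sigma$, $\Sigma^\circ$ be any companions of rank $n$ and weight $w$, and put $\phi=\p(\Sigma)/\p(\Sigma^\circ)$. There is a function $\beta$ such that $\rho_\Sigma(X)=\phi^k\beta^{m_+-m_-}$ for all $X$ as in Theorem \ref{T:Asai}, for a suitable constant $D(n,m)$.
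\end{prop}

\begin{proof}
If $n=1$, then $\Sigma=\Sigma^\circ$ and we take $\beta=1$. Let $n\geq2$ and write $\rho=\rho_\Sigma$. Below, $Y$ is always a pure sum of characters of weight $w-2T$, where $T$ is large in terms of the ranks and the weight differences that occur.

Let $X$ be admissible, with no block of weight $w$ or $w-2$, and suppose that $\rho(X)$ is defined. Suppose that $\Sigma\boxplus Y$ is admissible and alternates with $X$; either may have the larger rank. Apply Theorem \ref{T:RS} to $\Sigma\boxplus Y$ and to $\Sigma^\circ\boxplus Y$, each paired with $X^\vee$. The function $C$, the period $\p(X^\vee)$, and the non-zero factor $L(0,Y\times X^\vee)$ cancel in the quotient. With Proposition \ref{P:isobaric} we obtain
\begin{equation}\label{E:master}
\rho(X)=\p(\Sigma\boxplus Y)/\p(\Sigma^\circ\boxplus Y)=\phi\cdot\rho(Y\ab^{-1}).
\end{equation}

Theorem \ref{T:NV} gives, for each gap, a block of weight $w-1$ and rank $4n+1$ at which $\rho$ is defined. We put one of its points in that gap, $2n$ far above, and $2n$ far below. Let $X_*$ be the sum of these $n-1$ blocks. Its rank $m_*$ depends only on $n$, and its far points can be placed as far away and as far apart as we like.

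Call a character $y$ \emph{upper} if $|w(y)-w|>2m_*+10$, the point $s=0$ is critical for $\Sigma\times y^{-1}$, and the blue point of $y$ lies above the red points of $\Sigma$ at every $\iota_v$. Define \emph{lower} in the same way. By (\ref{E:noncentral}), $\rho(y)$ is defined in both cases.

Let $y$ and $y'$ be upper. Fix $T$, and then choose $X_*$ with its far points well beyond those of $y$ and $y'$. A single $Y$ makes $\Sigma\boxplus Y$ alternate with both $X_*\boxplus y$ and $X_*\boxplus y'$. By (\ref{E:master}), $\rho(y)=\rho(y')$. Call this value $\beta$. In the same way, $\rho$ has a constant value $\beta'$ on lower characters.

Next choose $Y$ such that $\Sigma\boxplus Y$ alternates with $X_*$ and both extreme points are red. Take an upper $y$ and a lower $y'$, of equal weight, beyond all these points. (We fix their weight before $T$.) Then $\Sigma\boxplus Y$ also alternates with $X_*\boxplus y\boxplus y'$. By (\ref{E:master}), $\beta\beta'=1$.

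Now let $X$ be as in Theorem \ref{T:Asai}, with $k=1$. Fix $T$ in terms of $n$ and $m$. Put one red character beyond each of the $m_++m_-$ outer points of $X$, before the next such point. There is room for this if $D(n,m)$ is large compared with $T$. Then $\Sigma\boxplus Y$ alternates with $X$, and $Y\ab^{-1}$ consists of $m_+$ upper and $m_-$ lower characters. So (\ref{E:master}) gives the formula. If $k=0$, choose $X_*$ with its far points beyond those of $X$. Apply the case $k=1$ to $X\boxplus X_*$ and to $X_*$, after enlarging $D(n,m)$, and divide.
\end{proof}

\section{Algebraicity for CM forms and the Asai $L$-functions}\label{S:Asai}

\subsection{CM motives}
We work with CM motives for absolute Hodge cycles \cite[Chapter I]{Sch88}, with coefficients in a number field inside $\C$. Suppose that a critical motive $M$ is a direct sum of motives induced from algebraic Hecke characters of CM-fields or totally real fields. Then Deligne's conjecture holds for $M$, by the theorems of Blasius \cite{Bla86} and Siegel (see also \cite[Chapter II]{Sch88}). If $L(0,M)\neq0$, this means that
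\begin{equation}\label{E:Blasius}
[L(0,M)]=[c^+(M)].
\end{equation}
Here $c^+(M)$ is the determinant of $M_B^+\to M_{dR}/F^0$ for the restriction of scalars to $\Q$, and $c^+(M)^\sigma$ is its component at the embedding $\sigma$ of the coefficients.

To compute $[c^+(M)]$, we may take any bases of the complexified Betti and de Rham spaces at the identity component, and transport them $\sigma$-linearly to the component at $\sigma$. Both spaces are direct sums over the embeddings of the base field. The transport fixes the embeddings on the Betti side, and it permutes them by $\sigma$ on the de Rham side. So $c^+(M)^\sigma$ is a product of local determinants and the sign of a permutation. This sign depends only on $\sigma$ and the Hodge types. The two computations below follow the method of \cite[\S\,7]{Del79}, \cite{Yos94}, and \cite{Har13}.

\subsection{Proof of Proposition \ref{P:CM}}\label{SS:CM}
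Let $M$ be the rank two CM motive over $F$ attached to $\Pi$, and let $N$ be the rank one motive $\chi(m)$. Then (\ref{E:Blasius}) applies to $M_n=\Sym^{2n}M\otimes(\det M)^{-n}\otimes N$.

Fix a real place and a component. Let $v_1$ span the first step of the Hodge filtration, and put $v_2=F_\infty v_1$. A de Rham basis adapted to the filtration has the form $e_1=x_1v_1$ and $e_2\equiv x_2v_2\bmod v_1$. A Betti eigenbasis has the form $b_\pm=c_\pm(v_1\pm v_2)$. Up to the factor $N$, the spaces $(M_n)_B^+$ and $(M_n)_{dR}/F^0$ have the bases
\[
\frac{b_+^{2n-2i}b_-^{2i}}{(b_+\wedge b_-)^n}\qquad\text{and}\qquad\frac{e_1^{n-i}e_2^{n+i}}{(e_1\wedge e_2)^n}\qquad(0\leq i\leq n).
\]
The scalars $c_\pm$ cancel in the determinant. So the local determinant is $r_n(x_1/x_2)^{n(n+1)/2}t^{n+1}$, where $r_n\in\Q^\times$ depends only on $n$, and $t$ is the local period of $N$. Let $\varepsilon(\sigma)$ be the sign of $\sigma$ as a permutation of the real places. Then
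\[
[L_n(m,\Pi,\chi)]=\Big(\varepsilon\cdot\Big[\prod_vt\Big]\Big)^{n+1}\cdot q^{n(n+1)/2},\qquad q=\Big[\prod_vx_1/x_2\Big].
\]
The case $n=0$ shows that $\varepsilon\cdot[\prod_vt]=[\Lambda_F(m,\chi)]$ when $m\geq1$ and ${\rm sgn}(\chi)=(-1)^m$. Tate twists extend this to all $m$. The case $n=1$ and (\ref{E:Sturm}) then give $q=[\Omega(\Pi)]$. \qed

\subsection{Proof of Theorem \ref{T:Asai}}\label{SS:Asai}
By Proposition \ref{P:position}, it remains to show for $n\geq2$ that
\begin{equation}\label{E:link}
\p(\Sigma)/\p(\Sigma^\circ)=[a(\Sigma)/a(\Sigma^\circ)].
\end{equation}
We use the theorem of Grobner--Harris--Lapid \cite{GHL16}, as extended in \cite[Theorem 7.3]{Che23}. It implies that \emph{for a block $\Sigma$, the function $[a(\Sigma)]/\p(\Sigma)$ depends only on $E$, $\Sigma_\infty$, and $\chi$}. It does not apply to $\Sigma^\circ$, which is not cuspidal. As in \cite{GL21}, we pass through an automorphic induction.

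Let $L$ be the compositum of $E$ with a totally real cyclic extension of $F$ of degree $n$. By \cite[Lemma 4.1.4]{CHT08} there is an algebraic character $\lambda$ of $L$ with $\lambda\lambda^c=\chi^{-1}\circ\Nm_{L/F}$, whose exponents at the $n$ embeddings above $\iota_v$ are those of $\Sigma$. Its automorphic induction $\Sigma_1$ \cite{AC89} is a block with the same archimedean component and the same $\chi$ as $\Sigma$. So we may replace $\Sigma$ by $\Sigma_1$ in (\ref{E:link}). Let $Z=\boxplus_jz_j$ be a pure sum of $n+1$ characters of weight $1-w$ which alternates with $\Sigma^\vee$. Write $\Sigma^\circ=\boxplus_i\xi_i$.

\begin{lemma}\label{L:Katz}
We can choose $\lambda$ and $Z$ such that $L(0,Z\times\Sigma_1)\cdot L(0,Z\times\Sigma^\circ)\neq0$.
\end{lemma}

\begin{proof}
We need $L(0,\mu)\neq0$ for the characters $\mu=\xi_iz_j$ of $E$ and $\mu=\lambda\cdot z_j\circ\Nm_{L/E}$ of $L$, all of weight $1$. Fix an odd prime $p$ which splits completely in $L$ and at which everything is unramified. Every CM-type of $E$ or $L$ is then $p$-ordinary. Let $\Gamma_E^-$ and $\Gamma_L^-$ be the Galois groups of the maximal anticyclotomic multiple $\Z_p$-extensions, and let $\Gamma^+$ be that of the cyclotomic $\Z_p$-extension.

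For each $\mu$, Katz \cite{Kat78} and Hida--Tilouine \cite[Theorem II]{HT93} construct an element $\mathcal L_\mu$ of the Iwasawa algebra of $\Gamma^-\times\Gamma^+$. Suppose that $\epsilon$ is an algebraic character of this group and that $\mu\epsilon$ is critical, of weight at least $1$, with the same CM-type as $\mu$. Then $\mathcal L_\mu(\epsilon)$ is a multiple of $L(0,\mu\epsilon)$, and the multiplier is non-zero if the weight exceeds $2$. Take $\epsilon$ with exponent $3k$ on the CM-type and $-k$ off it, with $k>0$ sufficiently divisible. The Euler product converges absolutely there, so $\mathcal L_\mu\neq0$.

Iwasawa algebras are domains, and a non-zero element is non-zero at some character of finite order. So we can choose a finite order character $\epsilon^+$ of $\Gamma^+$ at which no $\mathcal L_\mu$ specializes to zero. Then we choose a finite order character $\nu_E$ of $\Gamma_E^-$ with $\mathcal L_\mu(\nu_E\epsilon^+)\neq0$ for all the characters $\mu$ of $E$. Finally we choose a finite order character $\nu_L$ of $\Gamma_L^-$ with $\mathcal L_\mu(\nu_L\cdot\nu_E\circ\Nm_{L/E}\cdot\epsilon^+)\neq0$ for all the characters $\mu$ of $L$. Replace $z_j$ by $z_j\nu_E\epsilon^+$ and $\lambda$ by $\lambda\nu_L$. This does not change $\lambda\lambda^c$.
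\end{proof}

\begin{lemma}\label{L:motive}
Let $N$ be the motive of $Z$, and let $M$ be a CM motive over $E$ with the Hodge types of $\Sigma$. Then $[c^+(M\otimes N)]/[c^+(\As(M)\otimes\chi(1))]$ does not depend on $M$.
\end{lemma}

\begin{proof}
Fix a component and a place $\{\iota,\bar\iota\}$. Identify the Betti spaces of $M$ at $\iota$ and $\bar\iota$ by $F_\infty$, and call the result $V$. Let $v_1,\dots,v_n$ span the Hodge lines, ordered by decreasing Hodge number at $\iota$, and normalize them to have determinant $1$ in the Betti basis. De Rham bases at $\iota$ and $\bar\iota$ adapted to the filtrations have the form
\[
e_i\equiv x_iv_i\bmod(v_1,\dots,v_{i-1}),\qquad f_i\equiv y_iv_i\bmod(v_{i+1},\dots,v_n).
\]
Let $v_1',\dots,v_{n+1}'$ be the analogous basis for $N$.

For $M\otimes N$, the plus space is the diagonal in the sum of the two Betti spaces. Each $v_i\otimes v_j'$ lies outside $F^0$ at exactly one of $\iota$ and $\bar\iota$. By alternation, this embedding is $\iota$ for $i$ values of $j$, and $\bar\iota$ for the other $n+1-i$. So the local determinant is
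\[
\prod_{i=1}^nx_i^{-i}\,y_i^{-(n+1-i)}
\]
times a factor independent of $M$.

For $\As(M)\otimes\chi(1)$, the underlying space is $V\otimes V$, up to a line independent of $M$. Here $F^0$ is spanned by the $v_i\otimes v_j$ with $i<j$. Since the motive is critical, the plus space is $\Sym^2V$. The quotient by $F^0$ has the de Rham basis $e_i\otimes f_j$ with $i\geq j$. So the local determinant is $\prod_{i\geq j}(x_iy_j)^{-1}$ times a factor independent of $M$. This is the same monomial as before. The permutation signs are also independent of $M$.
\end{proof}

The central characters of $\Sigma_1$ and $\Sigma^\circ$ agree on $\A_F^\times$. Indeed, each restriction is $\chi^{-n}$ or $\chi^{-n}\eta$, and the archimedean component decides which. Theorem \ref{T:RS} and Lemma \ref{L:Katz} therefore give
\[
\p(\Sigma_1)/\p(\Sigma^\circ)=\big[L(0,Z\times\Sigma_1)/L(0,Z\times\Sigma^\circ)\big].
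\]
Let $M$ be the motive of $\Sigma_1$ or of $\Sigma^\circ$. Both $M\otimes N$ and $\As(M)\otimes\chi(1)$ are sums of motives induced from Hecke characters of fields between $F$ and $L$. These fields are CM or totally real, so (\ref{E:Blasius}) applies. By Lemma \ref{L:motive}, the right-hand side equals $[a(\Sigma_1)/a(\Sigma^\circ)]$. This proves (\ref{E:link}) and Theorem \ref{T:Asai}. \qed

\appendix
\section{Automorphy of tensor products}

We prove Proposition \ref{P:tensor}. We connect $\Pi$ to a CM elliptic curve by two congruences, following Taylor \cite{Tay02}. A restriction of scalars, as in \cite{Sno09}, keeps the two primes unramified in $F'$.

We use \cite[Theorem 4.2.1]{BLGGT14} in the following form. Let $E'$ be a CM-field, and let $r$ be a regular algebraic, totally odd, polarized $l$-adic representation of $G_{E'}$ of dimension $N$, potentially diagonalizable above $l$. Suppose that $l\geq2(N+1)$, that $\zeta_l\notin E'$, and that $\bar r|_{G_{E'(\zeta_l)}}$ is absolutely irreducible. If the polarized representation $\bar r$ has a potentially diagonalizable automorphic lift of level potentially prime to $l$, then $r$ is automorphic, of level potentially prime to $l$. Crystalline representations are potentially diagonalizable if they are ordinary, or if the base field is unramified and the weights are in the Fontaine--Laffaille range. This property is preserved by restriction and by tensor products \cite[\S\,1.4]{BLGGT14}.

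\subsection{Choice of the fields}
Call a prime \emph{large} if it exceeds $4m_0+R+\max_v\kappa_v+5$ and is unramified in $F$ and for $\Pi$. Choose a large prime $l$ which splits completely in the Hecke field of $\Pi$, and such that the attached $l$-adic representation $r$ satisfies $\bar r(G_F)\supset{\rm SL}_2(\mathbb F_l)$ \cite[\S\,3]{Dim05}. The quotient of $\det\bar r$ by the cyclotomic character is totally even. It cuts out a totally real abelian extension $F_0/F$.

Let $A_0$ be the curve $y^2=x^3-x$. Choose a large prime $l'\neq l$ with $l'\equiv1\bmod4$, unramified in $F_0$. The image of $G_{F_0}$ on $A_0[l']$ is then the normalizer of a split Cartan subgroup. Put $S=\{l,l'\}$. Let $L_0\supset F_0$ be the extension of $F$ cut out by $\bar r$, $A_0[l']$, and $\zeta_l$. Choose an imaginary quadratic field $K\not\subset L_0$ in which $l$ and $l'$ split.

By \cite[Lemma 4.1.2]{CHT08} there is a totally real solvable Galois extension $F_2/F$, linearly disjoint from $L_0K$, whose completions above $S$ are as large as we like. We require that over each of them $\bar r$ and $A_0[l']$ are trivial, and that some elliptic curve has good ordinary reduction and rational $ll'$-torsion. Put $F_3=F_0F_2$.

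Let $\mathcal X/F_3$ classify elliptic curves $A$ with symplectic isomorphisms $A[l]\simeq\bar r$ and $A[l']\simeq A_0[l']$. It is smooth and geometrically connected. It has points at the real places, since both representations are odd. At each place above $S$ it has a non-empty open set of points with good ordinary reduction. Apply the theorem of Moret-Bailly \cite[Proposition 3.1.1]{BLGGT14} to ${\rm Res}_{F_3/F}\mathcal X$. We obtain a totally real Galois extension $F'/F$, linearly disjoint from $L_0KF_2$, in which all places above $S$ split completely. We also obtain a point $A\in\mathcal X(F_3F')$ with good ordinary reduction above $S$.

Put $E'=F_3F'K$. The groups $G_{E'}$ and $G_{F_0}$ have the same image in ${\rm Gal}(L_0/F)$. Hence $\zeta_l,\zeta_{l'}\notin E'$. Moreover, $\bar r$ is absolutely irreducible on $G_{E'(\zeta_l)}$, and $A_0[l']$ is absolutely irreducible on $G_{E'(\zeta_{l'})}$.

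\subsection{Proof of Proposition \ref{P:tensor}}
Let $F_1$ and $E=F_1K$ be as in the proposition. Then $E'/F_1$ is Galois and solvable, and $l$ and $l'$ are unramified in $E$.

We begin with (2). Choose $u$ not above $S$, split over $F_1$, and split completely in $E'L_0$. Its norm $q$ is congruent to $1$ modulo $ll'$. By Zsigmondy's theorem there is a prime $t$ modulo which $q$ has order $m$; note that $t\neq l,l'$. Let $\tau$ be induced from a unitary tame character of the unramified extension of $E_u$ of degree $m$, whose restriction to the units has order $t$. The parameter of any unramified twist of $\tau$ stays irreducible modulo $l$ and modulo $l'$. Indeed, inertia acts through $m$ distinct characters, and Frobenius permutes them cyclically.

Let $X_0$ be as in (2), with $l$-adic and $l'$-adic representations $s_l$ and $s_{l'}$ \cite[Theorem 2.1.1]{BLGGT14}. They are crystalline in the Fontaine--Laffaille range, as is $r$. By local-global compatibility at $u$, their reductions are absolutely irreducible on $G_{E'L_0}$. This group acts trivially on $\bar r$ and on $A_0[l']$. By Burnside's theorem, $\bar r\otimes\bar s_l$ is therefore absolutely irreducible on $G_{E'(\zeta_l)}$, and $A_0[l']\otimes\bar s_{l'}$ is absolutely irreducible on $G_{E'(\zeta_{l'})}$. The tensor products below are totally odd and polarized, and they are regular by the condition on the exponents.

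Over $E'$, the representation $V_{l'}A_0\otimes s_{l'}$ is induced from a twist of $s_{l'}|_{G_{E'(\sqrt{-1})}}$. It is automorphic by \cite{AC89}. The lifting theorem at $l'$ shows that $V_{l'}A\otimes s_{l'}$ is automorphic over $E'$. Comparing traces of Frobenius, we see that $V_lA\otimes s_l$ is automorphic too. The lifting theorem at $l$ now shows that $r\otimes s_l$ is automorphic over $E'$. It is automorphic over $E$ by solvable descent \cite[Lemma 2.2.2]{BLGGT14}, and the automorphic representation is cuspidal. This proves (2).

The same argument with $X_0$ the trivial character shows that $r$ is automorphic over $E'$, and hence over $F_1$. The resulting $\Pi_1$ is non-CM, because $\bar r(G_{F_1})\supset{\rm SL}_2(\mathbb F_l)$. It is the base change of $\Pi$ at every place by local-global compatibility, so it is unramified above $S$. This proves (1). \qed

\end{document}
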